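# Kapranov's motivic zeta function is irrational over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field, including finite fields and $\mathbb C$, we show that there are surfaces whose motivic zeta function is irrational, even in the localized and completed Grothendieck rings of varieties. This answers Kapranov's rationality question in positive characteristic and disproves the Denef–Loeser conjecture over every field. The proof replaces symmetric powers of varieties by the Ganter–Kapranov symmetric powers of categories, or by Hilbert schemes. On their integral homology, the Hodge or slope decomposition has exactly the denominator $n!$ at a suitable prime.

## 1. Introduction

Let $k$ be a field and $\mathbb L=[\mathbb A^1]\in K_0(\mathrm{Var}_k)$. Put $\mathcal M_k=K_0(\mathrm{Var}_k)[\mathbb L^{-1}]$. Let $\widehat{\mathcal M}_k$ be its completion for the filtration whose step $F^m$ is spanned by the $[Y]\mathbb L^{-i}$ with $\dim Y-i\le -m$. Kapranov's zeta function is
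$$\zeta_X(t)=\sum_{n\ge0}[\mathrm{Sym}^nX]\,t^n .$$

A series $f\in A[[t]]$ is *rational* if $Bf$ is a polynomial for some $B\in 1+tA[t]$. Call $f$ *strongly irrational* if its image under some homomorphism from $A$ to a field is not rational. This is the negation of "pointwise rational", the weakest rationality notion of [LL2].

### Previous results

Kapranov [Ka] proved rationality for curves with a rational point and asked whether it always holds. Over a finite field, a positive answer would lift Dwork's theorem to the Grothendieck ring.

* **In $K_0(\mathrm{Var}_{\mathbb C})$.** Larsen and Lunts [LL1, LL2] proved that a surface has rational zeta function exactly when $\kappa=-\infty$. Shein [Sh] proved strong irrationality in any dimension $\ge2$ if $\kappa\ge0$ or some $h^{2i,0}\neq0$ with $i>0$. See [Bu] for a graded variant. These proofs use weak factorization and measures that kill $\mathbb L$.
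* **In $\mathcal M_k$.** Denef and Loeser conjectured that $\zeta_X$ is always rational [DL, Conjecture 7.5.1]. Larsen and Lunts [LL4] disproved this for a Kummer surface over $\mathbb Q$. They use Galois representations with image $\mathrm{SL}_2(\mathbb F_\ell)^2$, which do not exist over finite or algebraically closed fields. Their earlier argument [LL3] assumed the cut-and-paste conjecture, which is false [Bo]. The localized problem over $\mathbb C$ is left open in [Sh].

To my knowledge, no irrational example was known in $\mathcal M_k$ for $k$ algebraically closed, or in $K_0(\mathrm{Var}_k)$ for any $k$ of positive characteristic.

### New results

A surface over $\mathbb F_q$ is *supersingular* if every Frobenius eigenvalue on $H^2$ is $q$ times a root of unity.

**Theorem A.** *Let $S$ be a smooth projective geometrically connected surface over a field $k$. Assume that either*

1. *$\operatorname{char}k=0$ and $p_g(S)>0$, or*
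2. *$\operatorname{char}k=p$ and $S_{\bar k}$ is the base change of a non-supersingular surface over a finite field.*

*Then $\zeta_S$ is strongly irrational over $\widehat{\mathcal M}_k$, hence also over $\mathcal M_k$ and $K_0(\mathrm{Var}_k)$.*

For any $k$ one can take $S=E\times E$, where $E$ is an elliptic curve over the prime field, ordinary if the characteristic is positive. So **Kapranov's question has a negative answer, and the Denef–Loeser conjecture fails, over every field.**

**Theorem B.** *Let $X$ be a smooth projective geometrically connected variety over a field $k$ of characteristic $0$. Suppose $h^{a,b}(X)\neq0$ for some $a\ne b$ with $a+b$ even. Then $\zeta_X$ is strongly irrational over $K_0(\mathrm{Var}_k)/(\mathbb L-1)$, hence over $\mathcal M_k$.*

This applies, for example, to all smooth cubic fourfolds, which are not covered by [Sh] even before localization.

**Theorem C.** *For a smooth connected projective complex surface $S$, the series $\zeta_S$ is rational over $\mathcal M_{\mathbb C}$ if $\kappa(S)=-\infty$, and strongly irrational otherwise.*

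Theorems A and B use only published results. The case $p_g=0$ of Theorem C also uses the preprints [I, IK, KKPY].

### Method

Ganter and Kapranov [GK] define the symmetric power of a category by $\mathrm{Sym}^n\mathcal V=(\mathcal V^{\boxtimes n})^{S_n}$. Its invariants are sums over cycle types, with one copy of the invariant of $\mathcal V$ for each cycle [GK, 2.2.6 and §6.1]. Unlike the variety $\mathrm{Sym}^nX$, the category $\mathrm{Sym}^nD^b(X)$ is smooth, so it has a well-behaved integral K-theory lattice. For surfaces its geometric counterpart is the Hilbert scheme.

The decomposition by cycle types holds only rationally. We measure its integral failure and find exactly $v_\ell(n!)$. By Legendre's formula this involves the sum of the base-$\ell$ digits of $n$, which a rational series cannot produce.

The idea of looking for non-split structure at the prime $\ell$ in the $\ell$-th Hilbert scheme comes from [LL4]. Measures built from integral Hodge structures appear in [Ek, Ef].

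Throughout, $\lambda\vdash n$ is a partition with $r=r(\lambda)$ parts. The group $A_\lambda\subset S_r$ permutes equal parts. The number $z_\lambda=|A_\lambda|\prod\lambda_i$ is the order of a centralizer in $S_n$, so it divides $n!$.

## 2. Lemmas on power series

Let $F$ be a field with a real valuation $\nu$ and valuation ring $V$.

**Lemma 2.1.** *Suppose the reduction of $h\in V[[t]]$ to the residue field has infinitely many nonzero coefficients and arbitrarily long runs of zero coefficients. Then $h$ is not rational over $F$.*

*Proof.* Suppose $Bh$ is a polynomial with $0\ne B\in F[t]$. Scale $B$ so that $B\in V[t]$ and $\bar B\neq0$. Then $\bar B\bar h$ is a polynomial, so the coefficients of $\bar h$ eventually satisfy a linear recurrence. A long enough run of zeros forces all later coefficients to vanish. ∎

**Lemma 2.2.** *Let $\ell$ be a prime, and let $u,c\in V$ with $\nu(c)=1/(\ell-1)$. Let $f\in1+tF[[t]]$ and write*
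$$\prod_{i\ge1}f(u^{i-1}t^i)=\sum_{n\geq 0} Z_nt^n .$$
*If $\nu(Z_n)=-v_\ell(n!)$ for all $n$, then $f$ is not rational.*

*Proof.* Let $\Sigma(n)$ be the sum of the base-$\ell$ digits of $n$. Legendre's formula $v_\ell(n!)=(n-\Sigma(n))/(\ell-1)$ gives $\nu(c^nZ_n)=\Sigma(n)\nu(c)$.

Put $g(t)=f(ct)=1+\sum_{n\geq1} b_nt^n$. Then
$$\sum_n c^nZ_nt^n=g(t)\prod_{i\ge2}g\big((uc)^{i-1}t^i\big).$$
Suppose $b_j\in cV$ for $1\le j<n$. Every term of the $t^n$-coefficient on the right, other than $b_n$, contains a factor $(uc)^{(i-1)j}b_j\in c^2V$ with $i\geq2$. Hence $b_n\equiv c^nZ_n \pmod{c^2V}$, and $b_n\in cV$.

By induction, $(g-1)/c\in V[[t]]$. Its reduction has nonzero $t^n$-coefficient exactly when $\Sigma(n)=1$, that is, when $n$ is a power of $\ell$. Apply Lemma 2.1. ∎

**Lemma 2.3.** *Let $A\to A'$ be a ring homomorphism and $f=\sum a_nt^n\in A[[t]]$. If $f$ is strongly irrational over $A'$, it is so over $A$. The converse holds if $A\to A'$ is injective.*

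*Proof.* The first assertion is clear. By Kronecker's criterion, $f$ is strongly irrational exactly when some prime ideal omits infinitely many of the determinants $\det(a_{i+j})_{0\le i,j\le N}$. We may take this prime to be minimal. Every minimal prime of a subring is the contraction of a prime of the larger ring. ∎

**Corollary 2.4.** *It suffices to prove Theorems A and B for $k=\mathbb C$ and $k=\overline{\mathbb F}_p$.*

*Proof.* By Lemma 2.3 we may take $k$ algebraically closed. Let $k_1\subset k_2$ be algebraically closed fields. A relation in $K_0(\mathrm{Var}_{k_2})$ involves finitely many varieties and morphisms. It therefore spreads out over a finitely generated $k_1$-algebra. It specializes at a general $k_1$-point to a relation among varieties of the same dimensions.

Hence base change is injective on $K_0(\mathrm{Var})/(\mathbb L-1)$, on each $\mathcal M/F^m$, and so on $\widehat{\mathcal M}$. By Lemma 2.3, strong irrationality over $k_1$ and over $k_2$ are equivalent. Finally, a variety in characteristic $0$ descends geometrically to a countable algebraically closed field, which embeds in $\mathbb C$. ∎

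From now on $k=\mathbb C$ or $\overline{\mathbb F}_p$.

## 3. Graded lattices

Fix a prime $\ell\neq \operatorname{char}k$. Let $v$ be the valuation on $\overline{\mathbb Q}_\ell$ with $v(\ell)=1$, and let $\mathcal O$ be its valuation ring.

A *graded lattice* is a finite free $\mathbb Z_\ell$-module $\Lambda$ with a $\mathbb Q$-grading of $\Lambda\otimes\overline{\mathbb Q}_\ell$. We call the degree the *level*, and write $\pi_j$ for the projector onto level $j$. Put
$$\delta(\Lambda)=-\min\{v(x): x\text{ is a matrix entry of some }\pi_j\text{ in a basis of }\Lambda\}.$$
Call $\Lambda$ *split* if every $\pi_j$ preserves $\Lambda\otimes\mathcal O$. Tensor products of split lattices are split.

Let $\Omega$ be the fraction field of the group algebra $\overline{\mathbb Q}_\ell[T^{\mathbb Q}]$. Give it the Gauss valuation $v(\sum x_jT^j)=\min v(x_j)$, with valuation ring $W$. The automorphism $g=\sum_jT^j\pi_j$ of $\Lambda\otimes\Omega$ has a Smith normal form
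$$g=g_1\operatorname{diag}(d_1,\dots,d_N)\,g_2,\qquad g_1,g_2\in \mathrm{GL}_N(W),$$
in which the multiset of the $v(d_i)$ is unique. Define
$$\chi(\Lambda)=\sum_i y^{-v(d_i)}\in R:=\mathbb Z[y^{\mathbb Q}].$$
The ring $R$ is a domain.

**Lemma 3.1.** *The invariant $\chi$ is additive for direct sums and multiplicative for tensor products, and $\deg_y\chi(\Lambda)=\delta(\Lambda)$.*

*Proof.* The operator $g$ of a direct sum or tensor product is the direct sum or tensor product of the operators. The same then holds for normal forms. Moreover, $\min v(d_i)$ is the least valuation of an entry of $g$. This is $-\delta(\Lambda)$ by the definition of the Gauss valuation. ∎

For $Y$ smooth and projective, make $H^i(Y):=H^i_{\text{ét}}(Y,\mathbb Z_\ell)/\text{torsion}$ a graded lattice as follows.

* If $k=\mathbb C$, choose an isomorphism $\iota:\mathbb C\to\overline{\mathbb Q}_\ell$. Give $H^{a,b}$ level $a-b$.
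* If $k=\overline{\mathbb F}_p$, choose a valuation $w$ above $p$ on $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$. Take a model of $Y$ over $\mathbb F_q$. Give the generalized $\gamma$-eigenspace of geometric Frobenius on $H^i$ the level $2w(\gamma)/w(q)-i$. This does not depend on the model.

Levels are unchanged by Tate twists, which we suppress. They add under cup product, and algebraic classes have level $0$. Algebraic correspondences preserve levels.

The hypothesis of Theorem A says that $H^2(S)$ has a nonzero level. Indeed, over $\mathbb F_q$, if all levels vanish then each $\gamma/q$ is an algebraic integer whose conjugates all have absolute value $1$. It is therefore a root of unity.

Over $\mathbb C$, the Chern character also grades topological K-theory $K^*(Y)=K^0(Y)\oplus K^{-1}(Y)$. When treating a K-group as a graded lattice, we divide by torsion and tensor with $\mathbb Z_\ell$.

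**Lemma 3.2.** *Fix $Y$. For all large $\ell$, with suitable $\iota$ when $k=\mathbb C$, the lattice $H^*(Y)$ is split. The same holds for $K^*(Y)$ over $\mathbb C$.*

*Proof.* Over $\overline{\mathbb F}_p$, the characteristic polynomials of Frobenius are integral and independent of $\ell$, by Deligne. So the projectors onto generalized eigenspaces are obtained by evaluating finitely many fixed polynomials with algebraic coefficients at Frobenius. These coefficients are integral at all places above large $\ell$.

Over $\mathbb C$, let $A\subset \mathbb C$ be the ring generated by the entries of the $\pi_j$ in a $\mathbb Z$-basis. By Noether normalization, some $A[1/N]$ is integral over a polynomial ring $\mathbb Z[1/N][x_1,\dots,x_e]$. For $\ell\nmid N$, send the $x_i$ to algebraically independent elements of $\mathbb Z_\ell$ and extend this to an isomorphism $\iota$. Then $\iota(A)\subset\mathcal O$. ∎

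We shall use the following observation.

**(3.3)** *Suppose $\Lambda$ is split, has a unimodular pairing, and $\pi_m\ne0$. Then $(\pi_m\alpha,\beta)\in\mathcal O^\times$ for some members $\alpha,\beta$ of any given basis.*

This holds because a nonzero idempotent matrix over $\mathcal O$ has nonzero reduction.

## 4. Proof of Theorem A

### The measure

**Proposition 4.1.** *There is a ring homomorphism $\mu:K_0(\mathrm{Var}_k)\to R[s]$ such that:*

1. *$\mu(Y)=\sum_i\chi(H^i(Y))s^i$ for $Y$ smooth and projective. In particular $\mu(\mathbb L)=s^2$.*
2. *$\deg_s\mu(Y)\le2\dim Y$ for every $Y$.*
3. *$\mu(Y)=\mu(Y')$ if there is a radicial surjection $Y\to Y'$.*

*Hence $\mu$ extends to a homomorphism $\widehat{\mathcal M}_k\to R((s^{-1}))$.*

*Proof.* Let $DM$ be Voevodsky's category of effective geometric motives with $\mathbb Z_{(\ell)}$-coefficients. We use two known facts.

(a) Every variety $Y$ has a motive with compact support $M^c(Y)\in DM$, equal to $M(Y)$ if $Y$ is projective. It has localization triangles, a Künneth isomorphism, proper pushforward and flat pullback. See [V, §4], and [Ke, §5.3] in characteristic $p$.

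(b) For $d\le\infty$, let $\mathcal C_d$ consist of the direct summands of motives of smooth projective varieties of dimension $\le d$. Let $\mathcal D_d\subset DM$ be the thick subcategory they generate. Then the split Grothendieck group of $\mathcal C_d$ maps isomorphically onto $K_0(\mathcal D_d)$ [B1, Theorems 4.3.2 and 5.3.1, Proposition 5.2.2]. Also $\mathcal C_\infty$ is the category of effective Chow motives, and $\mathcal D_\infty=DM$ [V; B2, §2.1].

Each $H^i$ is an additive functor from $\mathcal C_\infty$ to graded lattices. By the Künneth formula and Lemma 3.1, $\sum\chi(H^i)s^i$ defines a ring homomorphism on $K_0(\mathcal C_\infty)=K_0(DM)$. Compose it with $[Y]\mapsto[M^c(Y)]$. This gives (1).

For (2), it suffices by (b) to prove $M^c(Y)\in\mathcal D_{\dim Y}$. By localization and induction on dimension, we may take $Y$ irreducible and shrink it. By Hironaka's theorem or Gabber's [B2, Proposition 1.2.1], we may then assume there is a finite flat cover $Y'\to Y$ of degree prime to $\ell$, with $Y'$ dense open in a smooth projective variety. Then $M^c(Y')\in\mathcal D_{\dim Y}$ by localization and induction, and $M^c(Y)$ is a summand of it.

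For (3), stratify to reduce to a finite flat radicial map. Pushforward and pullback of cycles compose, in either order, to its degree. That degree is invertible in $\mathbb Z_{(\ell)}$.

Finally, (2) gives $\mu(F^m)\subset s^{-2m}R[s^{-1}]$, so $\mu$ extends to the completion. ∎

### Hilbert schemes

Let $S$ be as in Theorem A, and let $S^{[n]}$ be its Hilbert scheme of $n$ points. Choose $\ell>3$, and $\iota$ if needed, so that $H^*(S)$ is split. Put $f=\mu(\zeta_S)$. Let $U_r\subset S^r$ be the complement of the diagonals.

**Lemma 4.2.** $\displaystyle\sum_n\mu(S^{[n]})t^n=\prod_{i\ge1}f(s^{2(i-1)}t^i)$.

*Proof.* This is the image of Göttsche's identity [Gö]. We recall the argument to show that it applies in characteristic $p$.

The space of pairs $(x,\xi)$, with $\xi$ of length $j$ supported at $x$, is Zariski locally trivial over $S$. Its fibre is a disjoint union of affine spaces $\mathbb A^{j-r(\lambda)}$, one for each $\lambda\vdash j$ [ES]. Fix piecewise trivializations.

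A point of $S^{[n]}$ now determines a finite subset of $S$ with a partition attached to each point. Such a labelled subset is equivalent to a sequence of effective zero-cycles $D_i$: the multiplicity of $x$ in $D_i$ is the number of parts equal to $i$ in the label of $x$. The degrees $m_i=\deg D_i$ satisfy $\sum im_i=n$.

Fix the multiset of labels, say of size $r$, and let $G\subset S_r$ permute equal labels. Up to stratification and radicial surjections, the corresponding loci in $\prod\mathrm{Sym}^{m_i}S$ and in $S^{[n]}$ are
$$U_r/G\quad\text{and}\quad (U_r\times\mathbb A^N)/G,\qquad N=\sum(i-1)m_i .$$
The group $G$ acts freely on $U_r$ and linearly on $\mathbb A^N$, so the second is a vector bundle over the first. Sum over the labels and use Proposition 4.1(3). ∎

**Proposition 4.3.** $\delta(H^*(S^{[n]}))=v(n!)$ *for all $n$.*

*Proof. Upper bound.* Let $\Gamma_\lambda\subset S^{r(\lambda)}\times S^{[n]}$ be the reduced locus of pairs $((x_i),\xi)$ such that the cycle of $\xi$ is $\sum\lambda_ix_i$. The theorem of de Cataldo and Migliorini [dCM, §§5.1 and 6], valid in all characteristics, gives
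$$\mathrm{id}=\sum_{\lambda\vdash n}\frac{(-1)^{n-r(\lambda)}}{z_\lambda}\,\Gamma_\lambda\circ{}^t\Gamma_\lambda
\qquad\text{on }H^*(S^{[n]},\mathbb Q_\ell).$$
Hence $\pi_j=\sum_\lambda\pm z_\lambda^{-1}\,\Gamma_\lambda\circ\pi_j\circ{}^t\Gamma_\lambda$. The $\Gamma_\lambda$ are integral cycles and each $H^*(S^r)$ is split. So $n!\,\pi_j$ is integral.

*Lower bound.* We use Chern classes of tautological K-theory classes.

Over $\mathbb C$, let $K(Y)$ be topological $K^0$. Over $\overline{\mathbb F}_p$, let $K(Y)$ be $\pi_0$ of $\ell$-adically completed, Bott-inverted algebraic K-theory. For smooth $Y$ the latter is étale K-theory, that is, $\ell$-adic complex K-theory of the étale homotopy type [T, §4; DF]. In both cases there are natural integral Chern classes, $c_1$ is surjective, and the Chern character is rationally an isomorphism onto even cohomology. In the étale case these maps are Galois equivariant, with the usual Tate twists.

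Pulling back to the universal subscheme and pushing forward to $S^{[n]}$ defines an exact functor on perfect complexes. It induces a linear map
$$K(S)\to K(S^{[n]}),\qquad e\mapsto e^{[n]}.$$
This map preserves levels under the Chern character. Over $\mathbb C$ that follows from the topological Riemann–Roch theorem. Over $\overline{\mathbb F}_p$ the functor is defined over a finite field, so the map commutes with Frobenius. The pullback of $e^{[n]}$ to $U_n$ is $\sum_i\mathrm{pr}_i^*e$.

The Hilbert–Chow morphism gives a level-preserving ring homomorphism
$$h:H^*(S^n,\overline{\mathbb Q}_\ell)^{S_n}\to H^*(S^{[n]},\overline{\mathbb Q}_\ell),\qquad \int h(x)=\frac1{n!}\int x .$$

Let $m>0$ be the largest level in $H^2(S)$. By duality the smallest is $-m$. By (3.3), choose integral classes $\alpha,\beta$ such that $\sigma=\pi_m\alpha$ and $\tau=\pi_{-m}\beta$ satisfy $\int\sigma\tau\in\mathcal O^\times$. Choose $e,e'\in K(S)$ with first Chern classes $\alpha,\beta$.

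The class $c_1(e^{[n]})-h(\sum\mathrm{pr}_i^*\alpha)$ vanishes on $U_n$. It therefore vanishes on the locus of reduced subschemes, so it is a combination of divisor classes. These have level $0$. Thus
$$\pi_mc_1(e^{[n]})=h\Big(\sum_i\mathrm{pr}_i^*\sigma\Big).$$

Every $\mathrm{ch}_i(e^{[n]})$ has levels in $[-m,m]$, because $\mathrm{ch}(e)$ does. By Newton's identities, $c_n-c_1^n/n!$ is a rational combination of products of fewer than $n$ of the $\mathrm{ch}_i$. Such products have no component of level $nm$. Also $\sigma^2=0$, since $H^4(S)$ has level $0$. Therefore
$$\pi_{nm}\,c_n(e^{[n]})=\frac1{n!}\,h\Big(\sum_i\mathrm{pr}_i^*\sigma\Big)^n=h(\sigma^{\otimes n}).$$
In the same way, $\pi_{-nm}\,c_n(e'^{[n]})=h(\tau^{\otimes n})$. It follows that
$$\int\pi_{nm}\big(c_n(e^{[n]})\big)\cdot c_n(e'^{[n]})=\frac1{n!}\Big(\int\sigma\tau\Big)^n .$$
Both Chern classes are integral, so $\pi_{nm}$ has an entry of valuation at most $-v(n!)$. ∎

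*Proof of Theorem A.* Give $F=\operatorname{Frac}R[s]$ the valuation $\nu=-\deg_y$. Lemma 3.1 and Proposition 4.3 give $\nu(\mu(S^{[n]}))=-v_\ell(n!)$. By Lemma 4.2, we can apply Lemma 2.2 with $u=s^2$ and $c=y^{-1/(\ell-1)}$. So $f$ is irrational over $F$, and hence over the extension field $\operatorname{Frac}R((s^{-1}))$. That field receives a homomorphism from $\widehat{\mathcal M}_k$ taking $\zeta_S$ to $f$. ∎

## 5. Proof of Theorem B

We work over $\mathbb C$, and the letter $k$ now denotes a cycle length. Let $d=\dim X$, and choose $\ell$ and $\iota$ so that $K^*(X)$ is split.

### Passing to symmetric powers of categories

Let a finite group $G$ act on a smooth projective variety $Y$. The equivariant Chern characters $\mathrm{ch}_g$ give an isomorphism [AS2]
$$K_G^*(Y)\otimes\mathbb C\cong\Big(\bigoplus_{g\in G}H^*(Y^g,\mathbb C)\Big)^G .$$
The levels on the $H^*(Y^g)$ make $K^*_G(Y)$ a graded lattice.

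A dg category is *geometric* if it is an admissible subcategory of $D^b(Y)$ for some smooth projective $Y$. The categories $D^b([Y/G])$ are geometric [BLS]. Let $K_0^{\rm gm}$ be the Grothendieck ring of geometric categories, with relations from semiorthogonal decompositions. There is a ring homomorphism
$$\mathrm{cat}:K_0(\mathrm{Var}_{\mathbb C})/(\mathbb L-1)\to K_0^{\rm gm}$$
sending a smooth projective $Y$ to $[D^b(Y)]$.

We have $\mathrm{Sym}^nD^b(X)=D^b([X^n/S_n])$ by [GK, 2.2.8]. Bergh, Gorchinskiy, Larsen and Lunts proved the conjecture of Galkin and Shinder:
$$\sum_n[\mathrm{Sym}^nD^b(X)]\,t^n=\prod_{i\ge1}\mathrm{cat}\big(\zeta_X(t^i)\big)\quad\text{in }K_0^{\rm gm}[[t]].\tag{5.1}$$
See [BGLL, §§4.2, 6.1, 6.2]. Their introduction states the identity for saturated categories. Their measure is constructed with values in $K_0^{\rm gm}$, and their proof uses only relations among derived categories of smooth projective Deligne–Mumford stacks, which hold in $K_0^{\rm gm}$.

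Topological K-theory extends to geometric categories as the image of the Fourier–Mukai projector. It is additive for semiorthogonal decompositions [BGLL, §4.3], and its value on $D^b([Y/G])$ is $K_G^*(Y)$ [HLP].

Fourier–Mukai transforms, including equivariant ones, preserve levels. Indeed, by the Lefschetz–Riemann–Roch formula they act on the cohomology of fixed loci through algebraic classes. So $\mathcal A\mapsto\chi(K^*(\mathcal A))$ is a well-defined additive map $K_0^{\rm gm}\to R$. Its composite with $\mathrm{cat}$ is a ring homomorphism $\mu_K$, by the Künneth formula and Lemma 3.1. Now (5.1) gives
$$\sum_n\chi\big(K^*_{S_n}(X^n)\big)t^n=\prod_{i\ge1}\mu_K(\zeta_X)(t^i).$$
By Lemma 2.2, with $u=1$ and $\nu=-\deg_y$, Theorem B follows from the next proposition.

**Proposition 5.1.** $\delta\big(K^*_{S_n}(X^n)\big)=v(n!)$ *for all $n$.*

### Proof of Proposition 5.1

The proof is an integral refinement of the Fock space description of these groups [W]. We work modulo torsion, and identify classes in $K^*(X^r)$ with their Chern characters.

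**Step 1: the pairing.** Let $\Psi_k$ multiply $H^i$ by $k^{i/2}$. If $g$ has cycle type $\lambda$, its fixed locus is $X^r$. For $\xi\in K^*_{S_n}(X^n)$ put
$$\xi_\lambda=(\Psi_{\lambda_1}^{-1}\otimes\dots\otimes\Psi_{\lambda_r}^{-1})\,\mathrm{ch}_g(\xi)\in H^*(X^r,\mathbb C)^{A_\lambda}.$$
These components determine $\xi$, and their formation preserves levels.

Let $\langle\xi,\eta\rangle\in\mathbb Z$ be the multiplicity of the trivial representation in the pushforward of $\xi\eta$ to a point. Write $(x,x')=\int xx'\,\mathrm{td}(X^r)$. We claim that
$$\langle\xi,\eta\rangle=\sum_{\lambda\vdash n}z_\lambda^{-1}(\xi_\lambda,\eta_\lambda).\tag{5.2}$$
In the Lefschetz formula [AS1], a $k$-cycle contributes the factor
$$\prod_x\frac{x}{\prod_{\omega^k=1}(1-\omega e^{-x})}=\prod_x\frac{x}{1-e^{-kx}}=k^{-d}\,\Psi_k(\mathrm{td}\,X),$$
where $x$ runs over the Chern roots of $X$. Now $\Psi_k$ is a ring automorphism, and $k^{-d}\Psi_k$ preserves integrals over $X$. Averaging over $g$ gives (5.2).

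For $e\in K^0(X)$, the trace of a $k$-cycle on $e^{\otimes k}$ is the Adams operation $\psi^ke$ [A], and $\mathrm{ch}\,\psi^k=\Psi_k\,\mathrm{ch}$. So the external power satisfies
$$(e^{\boxtimes n})_\lambda=e^{\otimes r(\lambda)}.\tag{5.3}$$

**Step 2: the lower bound.** Let $m$ be the largest level in $K^0(X)$. The hypothesis of Theorem B says that $m>0$. The pairing on $K^*(X)$ is unimodular by Poincaré duality. By (3.3), choose $e,e'\in K^0(X)$ with $(\pi_me,e')$ a unit.

By (5.3), the class $\pi_{nm}(e^{\boxtimes n})$ has only one nonzero component, namely $(\pi_me)^{\otimes n}$ at $\lambda=(1^n)$. Hence
$$\langle\pi_{nm}(e^{\boxtimes n}),e'^{\boxtimes n}\rangle=(\pi_me,e')^n/n!,$$
and $\delta\ge v(n!)$.

**Step 3: integral classes supported on one cycle type.** For $e\in K^*(X)$ of pure parity, we construct $P_k(e)\in K^*_{S_k}(X^k)$. Its only nonzero component will be at $\lambda=(k)$. That component will be $ke$ for $e$ even, and $\sqrt k\,e$ for $e$ odd.

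For $e$ even, multiply $e^{\boxtimes k}$ by $\sum(-1)^i\Lambda^i\rho$, where $\rho$ is the standard $(k-1)$-dimensional representation. The character $\det(1-g\mid\rho)$ is $k$ on $k$-cycles and $0$ elsewhere.

For $e$ odd, regard $e$ as a class in $K^0(X\times S^1)$ with Chern character $e\theta$, where $\theta$ generates $H^1(S^1,\mathbb Z)$. Restrict its $k$-th external power to $X^k\times S^1$ along the diagonal circle, and take the summand in $K^{-1}_{S_k}(X^k)$. On an element with two or more cycles, the Chern character vanishes because $\theta^2=0$. On a $k$-cycle it is $\Psi_k(e\theta)=\sqrt k\,\Psi_k(e)\theta$, as required.

For $e_I=e_1\otimes\dots\otimes e_r$ with factors of pure parity, put
$$P_\lambda(e_I)=\mathrm{Ind}_{\prod S_{\lambda_i}}^{S_n}\big(P_{\lambda_1}(e_1)\boxtimes\dots\boxtimes P_{\lambda_r}(e_r)\big).$$
By the induced character formula, its only nonzero component is at $\lambda$, where it equals
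$$\varepsilon_I\sum_{w\in A_\lambda}w(e_I),\qquad \varepsilon_I=\prod_{e_i\text{ even}}\lambda_i\prod_{e_i\text{ odd}}\sqrt{\lambda_i}.\tag{5.4}$$
Thus $P_\lambda$ extends to a level-preserving linear map $K^*(X)^{\otimes r}\to K^*_{S_n}(X^n)$. Let $\Lambda_0$ be the sum of the images of the $P_\lambda$. Since $K^*(X)$ is split, every $\pi_j$ preserves $\Lambda_0\otimes\mathcal O$.

**Step 4: the upper bound.** Let $e_I$ run through the tensor basis formed from a basis of $K^*(X)$ of pure parity. The dual basis, defined by $(e_I^\vee,e_J)=\delta_{IJ}$, consists of integral pure tensors with the same parities. We claim that
$$\xi=\sum_{\lambda}\sum_I\frac{\langle\xi,P_\lambda(e_I)\rangle}{N_{\lambda,I}}\,P_\lambda(e_I^\vee),\qquad N_{\lambda,I}=|A_\lambda|\prod_{e_i\text{ even}}\lambda_i .\tag{5.5}$$
Indeed, (5.2) and (5.4) give
$$\langle\xi,P_\lambda(e_I)\rangle=\frac{\varepsilon_I}{\prod_i\lambda_i}\,(\xi_\lambda,e_I),\qquad\text{while}\qquad N_{\lambda,I}=\frac{|A_\lambda|\,\varepsilon_I^2}{\prod_i\lambda_i}.$$
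So the $\lambda$-component of the right side of (5.5) is
$$\frac1{|A_\lambda|}\sum_{w\in A_\lambda}w\Big(\sum_I(\xi_\lambda,e_I)e_I^\vee\Big)=\xi_\lambda .$$

Each $N_{\lambda,I}$ divides $z_\lambda$, which divides $n!$. So (5.5) shows that $n!\,K^*_{S_n}(X^n)\subset\Lambda_0$. Hence $n!\,\pi_j$ is integral for all $j$, and $\delta\le v(n!)$. This proves Proposition 5.1 and Theorem B. ∎

## 6. Proof of Theorem C

If $\kappa(S)=-\infty$, then $\zeta_S$ is already rational over $K_0(\mathrm{Var}_{\mathbb C})$ [LL2, Theorem 1.1].

Suppose $\kappa(S)\ge0$. Blowing up a point multiplies $\zeta_S$ by $(1-\mathbb Lt)^{-1}$, so we may assume that $K_S$ is nef.

We use the following properties of Hodge atoms [KKPY, §5, in particular §5.2.6.1 and Lemma 5.24]. They rest on the blowup and projective bundle formulas for quantum cohomology [I, IK].

* Each smooth projective $Y$ has a finite multiset of atoms. This assignment extends to an additive map on $K_0(\mathrm{Var}_{\mathbb C})/(\mathbb L-1)$.
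* Each atom has a positive integer dimension, and the dimensions of the atoms of $Y$ sum to $b(Y):=\dim H^*(Y,\mathbb Q)$.
* If $Y$ is connected and $K_Y$ is nef, then $Y$ has exactly one atom.

Send an atom of dimension $N$ to $y^{-\log N}$. This gives an additive map
$$\varphi:K_0(\mathrm{Var}_{\mathbb C})/(\mathbb L-1)\to\mathbb Z[y^{\mathbb R}],$$
with $\varphi(Y)=y^{-\log b(Y)}$ whenever $Y$ is connected and $K_Y$ is nef.

The Hilbert–Chow morphism is crepant, so the $S^{[n]}$ and their products have nef canonical class. Hence $\varphi$ is a ring homomorphism on the subring $A$ generated by the $[S^{[n]}]$. Modulo $\mathbb L-1$, Göttsche's identity [Gö] reads
$$\sum_n[S^{[n]}]t^n=\prod_{i\geq1}\zeta_S(t^i).$$
By induction, the coefficients of $\zeta_S$ lie in $A$.

Write $\varphi(\zeta_S)=1+\sum a_nt^n$ and $Z_n=\varphi(S^{[n]})$. Use the valuation $\nu=-\deg_y$, with valuation ring $V$, and put $c=Z_1$. For $n\ge2$, the cohomology of $S^{[n]}$ contains $H^*(S)\oplus H^*(\mathrm{Sym}^nS)$ [dCM]. So $\nu(Z_n)>\nu(c)>0$.

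The product formula gives
$$Z_n=\sum_{i\mid n}a_i+(\text{products of at least two }a_j\text{ with }j<n).$$
By induction $a_n\in cV$. The residues $\bar a_n$ of $a_n/c$ then satisfy $\bar a_1=1$ and $\sum_{i\mid n}\bar a_i=0$ for $n>1$. So $\bar a_n$ is the Möbius function.

The Möbius function is nonzero at every prime. By the Chinese remainder theorem it has arbitrarily long runs of zeros. Lemma 2.1 shows that $\zeta_S$ is strongly irrational over $A$. By Lemma 2.3 it is strongly irrational over $K_0(\mathrm{Var}_{\mathbb C})/(\mathbb L-1)$, and hence over $\mathcal M_{\mathbb C}$. ∎

## References

[A] M. Atiyah, *Power operations in K-theory*, Quart. J. Math. 17 (1966).

[AS1] M. Atiyah, G. Segal, *The index of elliptic operators II*, Ann. of Math. 87 (1968).

[AS2] M. Atiyah, G. Segal, *On equivariant Euler characteristics*, J. Geom. Phys. 6 (1989).

[BGLL] D. Bergh, S. Gorchinskiy, M. Larsen, V. Lunts, *Categorical measures for finite group actions*, J. Algebraic Geom. 30 (2021).

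[BLS] D. Bergh, V. Lunts, O. Schnürer, *Geometricity for derived categories of algebraic stacks*, Selecta Math. 22 (2016).

[B1] M. Bondarko, *Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes*, J. K-Theory 6 (2010).

[B2] M. Bondarko, *$\mathbb Z[1/p]$-motivic resolution of singularities*, Compos. Math. 147 (2011).

[Bo] L. Borisov, *The class of the affine line is a zero divisor in the Grothendieck ring*, J. Algebraic Geom. 27 (2018).

[Bu] A. Burke, *Involution on the graded Grothendieck ring of varieties and $\mathbb D$-singularities*, arXiv:2508.17587.

[dCM] M. de Cataldo, L. Migliorini, *The Chow groups and the motive of the Hilbert scheme of points on a surface*, J. Algebra 251 (2002).

[DL] J. Denef, F. Loeser, *On some rational generating series occurring in arithmetic geometry*, in Geometric Aspects of Dwork Theory (2004).

[DF] W. Dwyer, E. Friedlander, *Algebraic and étale K-theory*, Trans. Amer. Math. Soc. 292 (1985).

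[Ef] A. Efimov, *Some remarks on L-equivalence of algebraic varieties*, Selecta Math. 24 (2018).

[Ek] T. Ekedahl, *The Grothendieck group of algebraic stacks*, arXiv:0903.3143.

[ES] G. Ellingsrud, S. Strømme, *On the homology of the Hilbert scheme of points in the plane*, Invent. Math. 87 (1987).

[GK] N. Ganter, M. Kapranov, *Symmetric and exterior powers of categories*, Transform. Groups 19 (2014).

[Gö] L. Göttsche, *On the motive of the Hilbert scheme of points on a surface*, Math. Res. Lett. 8 (2001).

[HLP] D. Halpern-Leistner, D. Pomerleano, *Equivariant Hodge theory and noncommutative geometry*, Geom. Topol. 24 (2020).

[I] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555.

[IK] H. Iritani, Y. Koto, *Quantum cohomology of projective bundles*, arXiv:2307.03696.

[Ka] M. Kapranov, *The elliptic curve in the S-duality theory and Eisenstein series for Kac–Moody groups*, arXiv:math/0001005.

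[KKPY] L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, *Birational invariants from Hodge structures and quantum multiplication*, arXiv:2508.05105.

[Ke] S. Kelly, *Voevodsky motives and $l$dh-descent*, Astérisque 391 (2017).

[LL1] M. Larsen, V. Lunts, *Motivic measures and stable birational geometry*, Mosc. Math. J. 3 (2003).

[LL2] M. Larsen, V. Lunts, *Rationality criteria for motivic zeta functions*, Compos. Math. 140 (2004).

[LL3] M. Larsen, V. Lunts, *Rationality of motivic zeta function and cut-and-paste problem*, arXiv:1410.7099.

[LL4] M. Larsen, V. Lunts, *Irrationality of motivic zeta functions*, Duke Math. J. 169 (2020).

[Sh] V. Shein, *Singularities of symmetric powers and irrationality of motivic zeta functions*, arXiv:2508.15065.

[T] R. Thomason, *Algebraic K-theory and étale cohomology*, Ann. Sci. École Norm. Sup. 18 (1985).

[V] V. Voevodsky, *Triangulated categories of motives over a field*, in Ann. of Math. Stud. 143 (2000).

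[W] W. Wang, *Equivariant K-theory, wreath products, and Heisenberg algebra*, Duke Math. J. 103 (2000).
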